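\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\Hb}{\mathbb H}
\newcommand{\I}{\mathbb I}
\newcommand{\N}{\mathbf N}
\newcommand{\cB}{\mathcal B}
\newcommand{\ba}{\mathbf a}
\newcommand{\bb}{\mathbf b}
\newcommand{\fa}{\mathfrak a}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\supp}{\operatorname{supp}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem*{defn}{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[The circular maximal operator on the Heisenberg group]{$L^p$--$L^q$ estimates for the circular maximal operator on the Heisenberg group}
\author{Claude}
\date{Autonomous unpublished manuscript}

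\begin{abstract}
We prove that the circular maximal operator on the Heisenberg group $\Hb^1$ is bounded on $L^p$ if and only if $p>2$. For the local operator we determine the range of $L^p$--$L^q$ boundedness up to two boundary segments: it is the triangle with vertices $(0,0)$, $(1/2,1/2)$, $(5/12,1/3)$. This removes the radial hypothesis from theorems of Beltran, Guo, Hickman and Seeger and of J.~Lee and S.~Lee. The triangle is smaller than the one conjectured by the latter authors.
\end{abstract}
\maketitle

\section{Introduction}

By theorems of Stein \cite{St} and Bourgain \cite{B}, the spherical maximal operator on $\R^d$, $d\ge2$, is bounded on $L^p$ exactly when $p>d/(d-1)$. It becomes $L^p$ improving if the radii are confined to $[1,2]$. The admissible exponents were found by Schlag \cite{Sc} and Schlag and Sogge \cite{SS}; for the boundary cases see \cite{L,LZ}.

Let $\Hb^1$ be $\R^2\times\R$ with the product
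\[(x,x_3)\cdot(y,y_3)=(x+y,\,x_3+y_3+x\cdot Ay),\qquad A(y_1,y_2)=(-y_2,y_1).\]
We study the averages
\[f*\sigma_t(x,x_3)=\int_{\mathbb S^1}f(x-ty,\,x_3-t\,x\cdot Ay)\,d\sigma(y)\]
and the maximal functions
\[M_{\Hb^1}f=\sup_{1<t<2}|f*\sigma_t|,\qquad \mathcal M_{\Hb^1}f=\sup_{t>0}|f*\sigma_t|.\]

The corresponding operators on $\Hb^n$ were introduced by Nevo and Thangavelu \cite{NeT}. For $n\ge2$, M\"uller and Seeger \cite{MS} and Narayanan and Thangavelu \cite{NaT} found the sharp $L^p$ range, and Roos, Seeger and Srivastava \cite{RSS} found the $L^p$--$L^q$ range up to endpoints. For $n=1$, boundedness for $p>2$ was announced in the preprint \cite{K1}, but the later literature, including the recent paper \cite{K2} by the same author, lists the problem as open.

The known results for $n=1$ concern Heisenberg radial functions, that is, functions of $(|x|,x_3)$. On this class Beltran, Guo, Hickman and Seeger \cite{BGHS} proved the $L^p$ bound for $p>2$. J.~Lee and S.~Lee \cite{LL} then showed that the $L^p$--$L^q$ range of $M_{\Hb^1}$ on this class is, up to borderline cases, the triangle with vertices $(0,0)$, $(1/2,1/2)$, $(3/7,2/7)$. For general functions they conjectured the triangle whose last vertex is $(3/8,1/4)$. We find the correct triangle.

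\begin{thm}\label{main}
Let $\mathbf T$ be the closed triangle with vertices $P_0=(0,0)$, $P_1=(1/2,1/2)$ and $P_2=(5/12,1/3)$. The inequality
\begin{equation}\label{pq}
\|M_{\Hb^1}f\|_q\lesssim\|f\|_p
\end{equation}
holds for all $f\in L^p(\Hb^1)$ if $(1/p,1/q)\in\{P_0\}\cup\big(\mathbf T\setminus(\overline{P_0P_2}\cup\overline{P_1P_2})\big)$. It is false if $(1/p,1/q)\notin\mathbf T$.
\end{thm}

\begin{thm}\label{global}
The operator $\mathcal M_{\Hb^1}$ is bounded on $L^p(\Hb^1)$ if and only if $p>2$.
\end{thm}

We do not decide \eqref{pq} on $\overline{P_0P_2}\cup\overline{P_1P_2}\setminus\{P_0,P_1\}$. The larger range in \cite{LL} is a special feature of radial functions.

The map $f\mapsto f*\sigma_t$ is a Fourier integral operator from $\R^3$ to $\R^4$ whose cone has signature $(2,2)$; see \cite{K1}, and \cite{MS,RSS} for the rank and curvature computations. Such a cone contains two families of planes, and we must control concentration along them.

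We use an induction on scales of Bourgain--Guth type \cite{BG}, with strips in place of caps as in the work on the hyperbolic paraboloid \cite{CL}. The transversal part is handled by the trilinear estimates of \cite{BCT,Be}, and one family of planes by rescaling. For the other family we lift the circles to phase space; compare the use of jets in \cite{Z}. In a limiting model the lifts project to straight lines in $\R^4$ whose directions lie on a twisted cubic. The multilinear Kakeya inequality then gives the vertex $P_2$. A path counting argument, following Christ \cite{Ch} and Tao and Wright \cite{TW}, gives the power decay needed to sum over frequencies.

The rescalings come from the classical fact that our circles are the chains of CR geometry \cite{Go}. Put $\Sigma_m=\{(z,w)\in\C^2:\Im w=m|z|^2\}$. Identify $\Hb^1$ with $\Sigma_{1/2}$ by $z=y_1+iy_2$, $\Re w=y_3$. The circle with center $(x,x_3)$ and radius $t$ is then the intersection of $\Sigma_{1/2}$ with the complex line
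\[w=i\bar xz+x_3+\tfrac i2(t^2-|x|^2),\qquad x=x_1+ix_2.\]
For $\ba,\bb\in\C$ and $s_0,\vartheta\in\R$, the projective maps sending $(z,w)$ to
\begin{equation}\label{proj}
(z+\bb,\ w+s_0+2im\bar\bb z+im|\bb|^2),\qquad (e^{i\vartheta}z,w),\qquad
\frac{(z+\ba w,\ w)}{1-2im\bar\ba z-im|\ba|^2w}
\end{equation}
preserve $\Sigma_m$ and take lines to lines. Given a circle and a point on it, the first map moves the point to the origin, and the third then moves the circle into $\{z=0\}$. A dilation in $z$ gives $m$ any prescribed positive value, and we are still free to rotate $z$. We call the resulting local coordinates $(\Re w,z)$ \emph{normal coordinates}. In them the nearby circles are
\begin{equation}\label{line}
z=\ba w+\bb,\qquad w=\Re w+im|z|^2,
\end{equation}
and $(x,x_3,t)\mapsto(\ba,\bb)$ is a local diffeomorphism.

\medskip
\noindent{\it Optimality of the range.}
The triangle $\mathbf T$ is defined by
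\[{\bf(a)}\ p\le q,\qquad{\bf(b)}\ 1+2/q\ge4/p,\qquad{\bf(c)}\ 5/q\ge4/p.\]
The first two conditions appear in \cite{LL}, and {\bf(a)} follows from left invariance. One example gives both {\bf(b)} and {\bf(c)}.

Take normal coordinates with $m=1$ at a point of a circle of radius $3/2$. Changing $t$ moves the line off the origin with nonzero speed, so after a rotation $\partial_t\Im\bb\ne0$ near the given circle. For small $\ell,\theta>0$ let $f$ be the characteristic function of
\[\{|\Re w|\le\ell,\ |\Re z|\le C\ell\theta,\ |\Im z|\le C\ell^2\theta^3\}.\]
Consider the circles with
\[|\Re\ba|\le\theta,\quad|\Re\bb|\le\ell\theta,\quad|\Im\ba|\le\ell\theta^3,\quad|\Im\bb|\le\ell^2\theta^3.\]
On these, \eqref{line} gives $z=\ba\Re w+\bb+O(\ell^2\theta^3)$ for $|\Re w|\le\ell$. So the average of $f$ is $\gtrsim\ell$. The corresponding set of $(x,x_3,t)$ has measure $\sim\ell^4\theta^8$, and each of its $t$-fibers has measure $O(\ell^2\theta^3)$. Hence $M_{\Hb^1}f\gtrsim\ell$ on a set of measure $\gtrsim\ell^2\theta^5$, and \eqref{pq} implies
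\[\ell\,(\ell^2\theta^5)^{1/q}\lesssim(\ell\theta)^{4/p}.\]
Letting $\ell\to0$ gives {\bf(b)}, and letting $\theta\to0$ gives {\bf(c)}.

Finally, Stein's function $|x|^{-1}|\log|x||^{-1}$, restricted to $\{|x|<1/2,\ |x_3|<10\}$, lies in $L^p$ for $p\le2$. Its local maximal function is infinite on $\{1<|x|<2,\ |x_3|<1\}$. This excludes $P_1$ and proves the necessity in Theorem \ref{global}.

\section{Proof of Theorems \ref{main} and \ref{global}}

Here we deduce both theorems from Propositions \ref{A} and \ref{Bp}, whose proofs occupy Section \ref{props}.

\subsection{A normal form}\label{nf}
Let $\tau,\kappa>0$ and $m=\kappa\tau$. Write $\Re w=y_1$ and $z=y_2+i\kappa y_3$. Parametrize the lines \eqref{line} by $X=(a,b,c,d)\in\R^4$, where
\[\ba=a+i\kappa c',\quad\bb=b+i\kappa d',\qquad c'=c-2\tau a^2b,\quad d'=d-\tau ab^2.\]
Then \eqref{line} becomes
\begin{equation}\label{eqs}
y_2=ay_1+b-\kappa^2\tau c'(y_2^2+\kappa^2y_3^2),\qquad y_3=c'y_1+d'+\tau a(y_2^2+\kappa^2y_3^2).
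\end{equation}
On any given bounded set, for $\tau\le1$ and small $\kappa$, these equations define curves $\gamma_X(s)=(s,\Gamma(X,s))$. We call them \emph{$(\tau,\kappa)$-curves}. They satisfy
\begin{equation}\label{model}
\Gamma(X,s)=(as+b,\ cs+d+\tau a^3s^2)+O(\kappa).
\end{equation}
Errors written $O(\kappa)$ are understood in every $C^N$ norm on bounded sets.

Fix $\chi\in C_c^\infty(-2,2)$ equal to $1$ on $[-1,1]$. Fix $\beta_0\in C_c^\infty(1/2,2)$ whose dyadic dilates sum to $1$ on $(0,\infty)$. Put $\beta(\zeta)=\chi(\zeta_1/\zeta_2)\beta_0(\zeta_2)$, $D'=(D_{y_2},D_{y_3})$ and $\I=[-1,1]^4$. For dyadic $\lambda\ge1$ define
\[T_\lambda f(X)=\int\big(\beta(D'/\lambda)f\big)(\gamma_X(s))\,\chi(s)\,ds.\]
Below, $\tau_0>0$ is a small absolute constant.

\begin{prop}\label{A}
For every $\epsilon>0$ there is $\kappa_0>0$ such that, for $\tau=\tau_0$ and $0<\kappa\le\kappa_0$,
\[\|T_\lambda f\|_{L^3(\I)}\le C_\epsilon\lambda^{-\frac13+\epsilon}\|f\|_{12/5}.\]
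\end{prop}

\begin{prop}\label{Bp}
There are $p_1\in(2,3)$ and $\epsilon_1,\kappa_0>0$ such that, for $\tau=\tau_0$ and $0<\kappa\le\kappa_0$,
\[\|T_\lambda f\|_{L^3(\I)}\le C\lambda^{-\frac13-\epsilon_1}\|f\|_{p_1}.\]
\end{prop}

In such estimates we may replace $\chi(s)$ by any amplitude $\mathfrak b(X,s)$ which is supported in $|s|\le1$ and has two bounded $s$-derivatives. Indeed, $\mathfrak b=\chi(s)\sum_k\mathfrak b_k(X)e^{iks}$ with $\sum_k\|\mathfrak b_k\|_\infty\lesssim1$, and multiplication by $e^{iky_1}$ commutes with $\beta(D'/\lambda)$.

Let $\widetilde f(s,\zeta)$ be the Fourier transform of $f$ in $(y_2,y_3)$. Then $T_\lambda=T[\chi(s)\beta(\zeta)]$, where
\begin{equation}\label{Ta}
T[\fa]f(X)=\frac1{(2\pi)^2}\iint e^{i\Gamma(X,s)\cdot\zeta}\,\fa(X,s,\zeta/\lambda)\,\widetilde f(s,\zeta)\,d\zeta\,ds.
\end{equation}
By \eqref{model}, $\nabla_{b,c,d}(\Gamma\cdot\zeta)=(\zeta_1,s\zeta_2,\zeta_2)+O(\kappa)$ on $\supp\beta$. This is a diffeomorphism in $(s,\zeta)$. So for a smooth compactly supported $\fa$ with $\zeta\in\supp\beta$, H\"ormander's $L^2$ theorem for oscillatory integrals gives, uniformly in the first coordinate $a$,
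\begin{equation}\label{L2}
\|T[\fa]f(a,\cdot)\|_{L^2(\R^3)}\le C_\fa\lambda^{-1/2}\|f\|_2.
\end{equation}

\subsection{Local maximal estimate}
Let $U=[0,1)^3$. Let $\mathcal P_\lambda$ be the Euclidean Littlewood--Paley operators on $\R^3$, with $\mathcal P_1$ containing the low frequencies. We claim that
\begin{equation}\label{st}
\|(\mathcal P_\lambda f)*\sigma_t\|_{L^q(U\times[1,2])}+\lambda^{-1}\|\partial_t((\mathcal P_\lambda f)*\sigma_t)\|_{L^q(U\times[1,2])}\lesssim\lambda^{-\alpha}\|f\|_p
\end{equation}
for $(p,q,\alpha)=(2,2,\frac12)$, $(\frac{12}5,3,\frac13-\epsilon)$ and $(p_1,3,\frac13+\epsilon_1)$.

The $t$-derivative is a sum of averages of the components of $\nabla\mathcal P_\lambda f$ with smooth amplitudes. So it suffices to bound the first term with an arbitrary smooth amplitude. Fix $\tau=\tau_0$ and an admissible $\kappa$. By compactness we may localize $(x,x_3,t)$, the point of the circle, and the direction of the frequency $\xi$ to small neighborhoods of given values.

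If the given covector $\xi$ is not normal to the circle at the given point, integration by parts along the circle gives $O(\lambda^{-N})$. Otherwise we pass to normal coordinates with $m=\kappa\tau$, rotated so that the covector is a positive multiple of $dy_3$. Up to $O(\lambda^{-N})$, the localized function then has Fourier support in $\{\xi_3\sim\lambda,\ |\xi_2|\le\xi_3\}$. The localized operator is thus a sum of $O(1)$ operators $T_{\lambda'}$, $\lambda'\sim\lambda$, with smooth amplitudes. Now \eqref{st} follows from \eqref{L2} and the two propositions.

Apply $\sup_t|F|^q\lesssim\int|F|^q+\int|F|^{q-1}|\partial_tF|$ to \eqref{st}, and use H\"older's inequality in the third case. This shows that the norm of $M_{\Hb^1}\mathcal P_\lambda:L^p\to L^q(U)$ is $O(1)$ at $P_1$, $O(\lambda^\epsilon)$ at $P_2$, and $O(\lambda^{-\epsilon_1})$ at $(1/3,1/3)$. It is trivially $O(1)$ at $P_0$. Every point of $\mathbf T\setminus(\overline{P_0P_2}\cup\overline{P_1P_2})$ is a convex combination of these four points with positive weight on $(1/3,1/3)$. At such a point interpolation gives
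\begin{equation}\label{decay}
\|M_{\Hb^1}\mathcal P_\lambda f\|_{L^q(U)}\lesssim\lambda^{-\varepsilon}\|f\|_p\quad\text{for some }\varepsilon=\varepsilon(p,q)\in(0,1).
\end{equation}

Choose $\eta\in C_c^\infty$ equal to $1$ on all circles with center in $U$ and radius at most $2$. Summing \eqref{decay} yields $\|M_{\Hb^1}f\|_{L^q(U)}\lesssim\|\eta f\|_p$. The left translates of $U$ by the subgroup $\Z^3$ tile $\Hb^1$, and those of $\supp\eta$ have bounded overlap. Since $p\le q$, Theorem \ref{main} follows.

\subsection{Global maximal estimate}
Let $2<p<\infty$ and $R_gf(u)=f(u\cdot g^{-1})$. Right translations preserve measure, and they move the points of a compact set by $O(|g|)$, where $|g|$ is the Euclidean norm. So for $|g|\le1$ Schur's test gives
\[\|\mathcal P_\lambda(\eta(R_gf-f))\|_p\lesssim\min(1,\lambda|g|)\,\|f\|_{L^p(U')}\]
with a fixed compact set $U'$. Using \eqref{decay} and summing as above, we obtain for all $g$
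\begin{equation}\label{cont}
\|M_{\Hb^1}(R_gf-f)\|_p\lesssim|g|^{\varepsilon}\|f\|_p.
\end{equation}

Let $\mathcal L\ge0$ be the left invariant sub-Laplacian. For $h\in C_c^\infty(\R)$ the operator $h(\mathcal L)$ is right convolution with a Schwartz function \cite{Hu}. Put $\Delta_j=\chi(4^{-j}\mathcal L)-\chi(4^{1-j}\mathcal L)$. Choose $\widetilde\Delta_j=h(4^{-j}\mathcal L)$, with $h\in C_c^\infty(0,\infty)$, so that $\Delta_j=\Delta_j\widetilde\Delta_j$. The kernel of $\Delta_j$ is a Heisenberg dilate, to scale $2^{-j}$, of a Schwartz function with mean zero. Hence \eqref{cont}, Minkowski's inequality and dilation invariance give
\[\Big\|\sup_{2^{-l}\le t\le2^{1-l}}|(\Delta_{l+j}f)*\sigma_t|\Big\|_p\lesssim2^{-\varepsilon j}\|\widetilde\Delta_{l+j}f\|_p,\qquad j\ge1,\ l\in\Z.\]
Also $\sum_l\|\widetilde\Delta_lf\|_p^p\lesssim\|f\|_p^p$, by interpolation between $L^2$ and $L^\infty$.

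For $t\sim2^{-l}$ write $f=\chi(4^{-l}\mathcal L)f+\sum_{j\ge1}\Delta_{l+j}f$. The average of the first term is dominated by the Hardy--Littlewood maximal function of $\Hb^1$. For the other terms we take the $\ell^p$ norm in $l$ and then sum in $j$. This proves Theorem \ref{global}.

\section{Proof of Propositions \ref{A} and \ref{Bp}}\label{props}

We prove both propositions by an induction on $\lambda$ that runs simultaneously over all $0<\tau\le\tau_0$ and $0<\kappa\le\kappa_0$.

\subsection{Symmetries and phase space}
The \emph{model curves} are those given by \eqref{model} with $\kappa=0$. They are permuted by translations, by the shears $y\mapsto(y_1,y_2,y_3+c_0y_1+\psi_0y_2)$, and by
\begin{equation}\label{gal}
y\mapsto\big(y_1,\ y_2+a_0y_1,\ y_3+\tau(3a_0y_2^2+3a_0^2y_1y_2+a_0^3y_1^2)\big).
\end{equation}
We call compositions of these maps \emph{model symmetries}. If $G$ takes curves to curves, $G^\sharp$ denotes the induced map of the parameter $X$. For each of the generators above, $G^\sharp$ preserves volume. Only \eqref{gal} changes $a$, and it replaces $a$ by $a+a_0$.

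Up to $O(\kappa)$, each generator is one of the maps \eqref{proj}, with $\bb=b_0+i\kappa d_0$, $\vartheta=\kappa\psi_0$, $\ba=i\kappa c_0$ or $\ba=a_0$. In the last case this is seen by multiplying
\begin{align*}
z+a_0w&=y_2+a_0y_1+i\kappa(y_3+\tau a_0y_2^2)+O(\kappa^2),\\
(1-2ima_0z-ima_0^2w)^{-1}&=1+i\kappa\tau(2a_0y_2+a_0^2y_1)+O(\kappa^2).
\end{align*}
Thus, for each model symmetry $G$ with bounded coefficients, there is a map $G_\kappa=G+O(\kappa)$ which permutes the $(\tau,\kappa)$-curves exactly. Two points of a curve determine $X$ smoothly, so $G_\kappa^\sharp=G^\sharp+O(\kappa)$.

We also use the dilations $\mathcal Dy=(\ell y_1,\ell\theta y_2,\ell\theta\phi y_3)$. By \eqref{eqs}, $\mathcal D$ takes $(\tau',\kappa')$-curves exactly to $(\tau,\kappa)$-curves, where
\begin{equation}\label{dil}
\tau'=\tau\ell\theta^2/\phi,\qquad\kappa'=\kappa\phi,\qquad\mathcal D^\sharp X=(\theta a,\ell\theta b,\theta\phi c,\ell\theta\phi d).
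\end{equation}

To a covector $(y,\xi)$ with $\xi_3>0$ we associate $\mathbf y=(y,y_4,y_5)\in\R^5$, where $(y_4,y_5)=-(\xi_1,\xi_2)/\xi_3$. Model symmetries and dilations act on $\R^5$ through their action on covectors. Model symmetries act transitively and preserve volume. They preserve each of the vector fields
\[Z_a=\partial_1+a\partial_2+(y_4+ay_5)\partial_3-\tau a^3\partial_4+3\tau a^2\partial_5,\]
except that \eqref{gal} takes $Z_a$ to $Z_{a+a_0}$.

A point $(X,s,\zeta)$ in \eqref{Ta} has an \emph{input covector} $(\gamma_X(s);-\partial_s\Gamma\cdot\zeta,\zeta)$ and an \emph{output frequency} $\Xi=\nabla_X(\Gamma\cdot\zeta)$. Put $\psi=-\zeta_1/\zeta_2-3\tau a^2s$. Up to $O(\kappa)$, the input covector corresponds to
\begin{equation}\label{lift}
\widetilde\gamma_{X,\psi}(s)=(s,\ as+b,\ cs+d+\tau a^3s^2,\ c-a\psi-\tau a^3s,\ \psi+3\tau a^2s).
\end{equation}
This is an integral curve of $Z_a$. The output frequency satisfies
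\begin{equation}\label{out}
L_X\Xi:=(\Xi_a,\ \Xi_b+3\tau a^2\Xi_c,\ \Xi_c,\ \Xi_d)=\zeta_2\big((-\psi s,-\psi,s,1)+O(\kappa)\big).
\end{equation}

Moreover, there is a linear map $L_X'=L_X+O(\kappa)$ which takes all output frequencies at $X$ exactly into the cone $\mathcal C=\{\Xi_a\Xi_d=\Xi_b\Xi_c\}$. For $X=0$ the identity works, because $\Gamma=(as+b,cs+d)+O(|X|^3)$ by \eqref{eqs}. For general $X$, let $G$ be \eqref{gal} followed by a shear with $\psi_0=0$ and a translation in $(y_2,y_3)$. Choose its four coefficients so that $G_\kappa^\sharp(0)=X$, and let $L_X'$ be the transpose of $dG_\kappa^\sharp(0)$.

\subsection{The induction quantity}
Let $K$ be large and $\delta=1/K$. After $K$ we choose $\kappa_0$ small and $R$ large, and then we consider $\lambda\ge\lambda_0(K)$. From now on the constants implicit in $\lesssim$ do not depend on $K,R,\tau,\kappa,\lambda$. Constants written $C_K$ may depend on $K$ and on the choices made in terms of $K$.

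Write $\Op(n)=n(y,D/\lambda)$. All our symbols and amplitudes have derivatives bounded in terms of $K$, independently of $R$. We call an error \emph{negligible} if it is $O_{K,N}(\lambda^{-N})$ times the norm of $f$ for every $N$. We use three standard consequences of stationary phase \cite{Zw}.
\begin{itemize}
\item $T[\fa]\Op(n)$ is negligible if $n$ vanishes near the input covectors of $\supp\fa$.
\item For a multiplier $h$ on $\R^4$ we have $h(D/\lambda)T[\fa]=T[\fa']$ up to a negligible error, with $\fa'$ supported in $\supp\fa\cap\{\Xi\in\supp h\}$.
\item A diffeomorphism transports phase space localization by its action on covectors, up to a negligible error.
\end{itemize}
Negligible terms are omitted from the displays. They are absorbed in the term $C_K\lambda^{-\epsilon_0}$ of the final recursions.

We shall add up arbitrary collections of phase space cutoffs, and such sums are not bounded on $L^p$ uniformly in $K$. For $2<p<3$ we therefore use the norm
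\[\|f\|_{p,\lambda}=\big\|(|f|^2*\varphi_{R/\lambda})^{1/2}\big\|_p\le\|f\|_p,\]
where $\varphi_r$ is the $L^1$ normalized characteristic function of the ball of radius $r$. If $\widehat f$ is supported in $|\xi|\lesssim\lambda$, then $\|f\|_p\le C_K\|f\|_{p,\lambda}$ by Bernstein's inequality.

\begin{lem}\label{orth}
Let $\{n_j\}$ be a finite family of symbols whose cardinality and derivatives are bounded in terms of $K$. Suppose $|n_j|\lesssim1$ and $\sum_j|n_j|^2\lesssim M$, where $M\ge1$. If $R$ and $\lambda$ are large enough, then
\[\|\Op(n_j)f\|_{p,\lambda}\lesssim\|f\|_{p,\lambda},\qquad\sum_j\|\Op(n_j)f\|_{p,\lambda}^r\lesssim M\|f\|_{p,\lambda}^r\quad(r=p,3).\]
\end{lem}

\begin{proof}
Tile $\R^3$ by cubes $q_k$, $k\in\Z^3$, of side $R/\lambda$. Then $\|f\|_{p,\lambda}$ is comparable to $(R/\lambda)^{3/p-3/2}$ times the $\ell^p$ norm of $(\|f\|_{L^2(q_k)})_k$.

For large $\lambda$, the $L^2$ norm of $\Op(n_j)$ is $O(1)$, and that of the vector valued operator $(\Op(n_j))_j$ is $O(M^{1/2})$. If $q_k$ and $q_{k'}$ do not touch, integration by parts bounds the norms from $L^2(q_{k'})$ to $L^2(q_k)$ by $C(K)(R|k-k'|)^{-4}$. Here $C(K)$ does not depend on $R$, so we may take $R^4\ge C(K)$. With $F_k=\sum_{k'}(1+|k-k'|)^{-4}\|f\|_{L^2(q_{k'})}$ we get
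\[\|\Op(n_j)f\|_{L^2(q_k)}\lesssim F_k,\qquad\sum_j\|\Op(n_j)f\|_{L^2(q_k)}^2\lesssim MF_k^2.\]
Hence $\sum_j\|\Op(n_j)f\|_{L^2(q_k)}^p\lesssim MF_k^p$. Summing in $k$ gives the first bound and the case $r=p$. Together these imply the case $r=3$.
\end{proof}

Write $1/p=1/3+\nu$ and fix $\mu\ge\nu$. Let $\N(\lambda)$ be the least constant such that
\[\tau^\mu\lambda^{1/3}\|T_\lambda f\|_{L^3(\I)}\le\N(\lambda)\|f\|_{p,\lambda}\]
for all $f$, all $0<\tau\le\tau_0$ and all $0<\kappa\le\kappa_0$. Clearly $\N(\lambda)\le C_K$ for $\lambda\le\lambda_0(K)$. The remark on amplitudes in Section \ref{nf} applies to this inequality too. Let $\N^*(r)$ be the maximum of $\N$ over dyadic numbers in $[r/16,16r]$, and set
\[\alpha_1=\tfrac13-3\nu-\mu,\qquad\alpha_2=\tfrac13-2\nu-2\mu,\qquad\alpha_3=\mu-\nu.\]

\subsection{Rescaling}

\begin{lem}\label{resc}
Let $\ell,\theta,\phi\in[\delta,1]$ and $\tau\le\tau_0\phi$. Let $I,\omega,J$ be intervals of lengths $O(\ell),O(\theta),O(\phi)$. Suppose that $f$ is supported in $\{y_1\in I\}$ and that $\widehat f$ is supported in $\{-\xi_2/\xi_3\in J\}$. The first condition may be dropped if $\ell=1$, and the second if $\phi=1$. Then
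\[\tau^\mu\lambda^{1/3}\|T_\lambda f\|_{L^3(2\I\cap\{a\in\omega\})}\lesssim\ell^{\alpha_1}\theta^{\alpha_2}\phi^{\alpha_3}\,\N^*(\ell\theta\phi\lambda)\|f\|_{p,\lambda}.\]
\end{lem}

\begin{proof}
Put $g=\chi(y_1)\beta(D'/\lambda)f$, so that $T_\lambda f(X)=\int g(\gamma_X(s))\,ds$. Split $\omega$ into $O(1)$ pieces, and do the same to $g$ using smooth cutoffs in $y_1$ and $\xi_2/\xi_3$. We may then assume that $I,\omega,J$ have lengths $\ell,\theta,\phi$ and bounded centers $s_0,a_0,\psi_0$, and that $g$ satisfies both support conditions. By Lemma \ref{orth}, $\|g\|_{p,\lambda}\lesssim\|f\|_{p,\lambda}$.

Let $G_0$ be \eqref{gal}, followed by the shear by $\psi_0y_2$ and the translation of $y_1$ by $s_0$. For $n\in\Z^3$ put
\[H_ny=(y_1,\,y_2+n_1,\,y_3+n_2y_1+n_3),\qquad S_n^0=G_0\mathcal DH_n.\]
Since $H_n^\sharp$ is translation by $(0,n)$, the sets $(S_n^0)^\sharp(\frac12\I)$ tile $\{a\in\omega\}$. Keep only those $n$ whose tile meets $2\I$. For these, $G_n=G_0\mathcal DH_n\mathcal D^{-1}$ is a model symmetry with bounded coefficients.

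The map $S_n=(G_n)_\kappa\mathcal D$ takes $(\tau',\kappa')$-curves to $(\tau,\kappa)$-curves, and \eqref{dil} gives $\tau'\le\tau_0$ and $\kappa'\le\kappa_0$. By our choice of $\kappa_0$, the map $(S_n^0)^{-1}S_n$ and the corresponding map of parameters are as close to the identity as we wish, in $C^3$ on the cubes of side $20$ about the origin. In particular the sets $S_n^\sharp(\I)$ cover $2\I\cap\{a\in\omega\}$.

If $\mathbf y=S_n^0\mathbf y'$ and $\mathbf y'\in[-5,5]^5$, or more generally if the first three coordinates of $\mathbf y'$ are at most $5$ in size, then $y_5=\psi_0+\phi y_5'+O(\tau)$. Since $\tau\le\tau_0\phi$ and $\tau_0$ is small,
\begin{equation}\label{slope}
y_5\in J\quad\Longrightarrow\quad|y_5'|\le3/4.
\end{equation}
By \eqref{lift}, the input covectors with $X\in S_n^\sharp(\I)$, $s\in I$ and $-\zeta_1/\zeta_2\in J$ therefore lie in $S_n^0([-3,3]^5)$.

Take $\Theta\in C_c^\infty((-5,5)^5)$ equal to $1$ on $[-4,4]^5$, and $\beta_1\in C_c^\infty(1/8,8)$ equal to $1$ on $[1/4,4]$. Put
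\[g_n=\Op\big(\Theta((S_n^0)^{-1}\mathbf y)\beta_1(\xi_3)\big)g.\]
On $S_n^\sharp(\I)$ we may replace $g$ by $g_n$, after inserting a cutoff to $|s-s_0|\le\frac34\ell$. Changing variables, we get
\[T_\lambda f(S_n^\sharp X')=\ell\int(g_n\circ S_n)(\gamma'_{X'}(s))\,\mathfrak b(X',s)\,ds,\qquad X'\in\I.\]
Here $\gamma'$ denotes the $(\tau',\kappa')$-curves, and $\mathfrak b$ is supported in $|s|\le1$ and bounded in $C^2$.

Let $\lambda'=\ell\theta\phi\lambda$. By \eqref{slope}, up to a negligible error $g_n\circ S_n$ has Fourier support in $\{\lambda'/3\le\xi_3\le3\lambda',\ |\xi_2|\le\xi_3\}$. It is thus reproduced by the sum of $\beta(D'/\lambda'')$ over dyadic $\lambda''\in[\lambda'/16,16\lambda']$.

The Lipschitz constant of $S_n^{-1}$ is $O(\lambda/\lambda')$. Consequently
\[|g_n\circ S_n|^2*\varphi_{R/\lambda''}\lesssim\big((|g_n|^2*\varphi_{R/\lambda})\circ S_n\big)*\varphi_{CR/\lambda'},\]
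and so $\|g_n\circ S_n\|_{p,\lambda''}\lesssim(\ell^3\theta^2\phi)^{-1/p}\|g_n\|_{p,\lambda}$. The definition of $\N$ now gives
\[\|T_\lambda f\|_{L^3(S_n^\sharp(\I))}\lesssim\ell\,(\ell^2\theta^4\phi^2)^{\frac13}(\tau')^{-\mu}(\lambda')^{-\frac13}(\ell^3\theta^2\phi)^{-\frac1p}\,\N^*(\lambda')\|g_n\|_{p,\lambda}.\]
The factor in front of $\N^*$ equals $\tau^{-\mu}\lambda^{-1/3}\ell^{\alpha_1}\theta^{\alpha_2}\phi^{\alpha_3}$.

Finally, $H_n$ acts on $\R^5$ by adding $n_1$, $n_2y_1+n_3$, $n_2$ to $y_2,y_3,y_4$. Hence the sets $S_n^0([-5,5]^5)$ have bounded overlap. Lemma \ref{orth} gives $\sum_n\|g_n\|_{p,\lambda}^3\lesssim\|g\|_{p,\lambda}^3$, which completes the proof.
\end{proof}

\subsection{The trilinear estimate}
From now on $I$ and $J$ denote intervals of length $\delta$ centered in $\delta\Z\cap[-4,4]$. Three pairs $(I_j,J_j)$ are \emph{separated} if the centers of the $I_j$ are pairwise at least $10\delta$ apart, and so are the centers of the $J_j$.

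We quote two theorems on trilinear estimates in $\R^4$. The first is due to Bennett, Carbery and Tao \cite[\S\S5--6]{BCT}; see also \cite[\S5]{BG}. Let
\[E_jg(X)=\int_{\R^3}e^{i\lambda\Phi_j(X,u)}\fa_j(X,u)g(u)\,du,\qquad j=1,2,3,\]
with smooth compactly supported amplitudes. Suppose that $\partial_u\nabla_X\Phi_j$ has rank $3$, and that the normals to the three hypersurfaces $u\mapsto\nabla_X\Phi_j(X,u)$ are linearly independent. Then
\begin{equation}\label{BCT}
\|E_1g_1E_2g_2E_3g_3\|_1\le C_\epsilon\lambda^{-4+\epsilon}\prod_j\|g_j\|_2.
\end{equation}
The constant is uniform when the hypotheses and the derivative bounds hold uniformly.

The second is due to Bejenaru \cite[Theorem 1.2]{Be}. Let $S_1,S_2,S_3$ be smooth compact pieces of hypersurfaces, with unit normals $N_j$ and shape operators $W_j$. Suppose that $N_1\wedge N_2\wedge N_3\ne0$ at every triple of points. Suppose also that $N_1\wedge N_2\wedge N_3\wedge W_jv\ne0$ for each $j$ and each nonzero $v\perp N_1,N_2,N_3$. Then the trilinear extension estimate from $L^2\times L^2\times L^2$ to $L^r(\R^4)$ holds for $r>14/15$. Consequently, if $\widehat v_j$ is supported in the $\varrho$-neighborhood of $S_j$, then on every ball of radius $1/\varrho$
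\begin{equation}\label{Bej}
\|v_1v_2v_3\|_{L^r}\le C\prod_j\varrho^{1/2}\|v_j\|_2.
\end{equation}
To deduce \eqref{Bej}, write $S_j$ as a graph and expand the exponential of the vertical displacement in its Taylor series.

\begin{lem}\label{tri}
Let $(I_j,J_j)$, $j=1,2,3$, be separated. Let $\fa_j$ be supported where $X\in2\I$, $\zeta\in\supp\beta$, $s\in3I_j$ and $\psi\in3J_j$. Then for some $\epsilon_0=\epsilon_0(p)>0$
\[\Big\|\prod_jT[\fa_j]f\Big\|_1^{1/3}\le C_K\lambda^{-\frac13-\epsilon_0}\|f\|_{p,\lambda}.\]
\end{lem}

\begin{proof}
Let $S_j=\{r(-\psi s,-\psi,s,1):1/4\le r\le4,\ s\in4I_j,\ \psi\in4J_j\}\subset\mathcal C$. By \eqref{out}, $L_X'$ maps the output frequencies of $\fa_j$ at $X$ into $S_j$.

Let $\mathsf Q$ be the symmetric matrix of the quadratic form defining $\mathcal C$, and take points $\Xi^j\in S_j$. Then $\Xi^i\cdot\mathsf Q\Xi^j$ is a nonzero multiple of $(s_i-s_j)(\psi_i-\psi_j)$. This Gram matrix has zero diagonal and nonzero entries elsewhere, so it is invertible. Thus the normals $\mathsf Q\Xi^j$ are independent. Moreover, a nonzero $v$ orthogonal to all three normals is not in the span of the $\Xi^j$. Since $W_jv$ is a nonzero multiple of $\mathsf Qv$ modulo $N_j$, the hypotheses of both theorems hold. The constants depend only on $K$.

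Put $u_j=T[\fa_j]f_j$. Rescaling $\zeta$ in \eqref{Ta}, we get from \eqref{BCT}
\begin{equation}\label{t2}
\|u_1u_2u_3\|_1\le C_{K,\epsilon}\lambda^{-1+\epsilon}\prod_j\|f_j\|_2.
\end{equation}
We next show that
\begin{equation}\label{tinf}
\|u_1u_2u_3\|_1\le C_K\lambda^{-1-\frac1{30}}\prod_j\|f_j\|_\infty.
\end{equation}

Let $\|f_j\|_\infty\le1$, so that $|u_j|\le C_K$. Cover $2\I$ by boundedly overlapping balls $\Delta$ of radius $\lambda^{-1/2}$. Let $u_{j,\Delta}$ be $u_j$ times a bump function which equals $1$ on $\Delta$ and is supported in $2\Delta$. Up to a negligible error, $u_{j,\Delta}$ depends only on the values of $f_j$ in a tube of volume $O(\lambda^{-1})$. Integrating \eqref{L2} in $a$ gives
\[\|u_{j,\Delta}\|_2^2\le C_K\lambda^{-5/2},\qquad\sum_\Delta\|u_{j,\Delta}\|_2^2\le C_K\lambda^{-1}.\]

The Fourier transform of $u_{j,\Delta}$ is negligible outside the $\lambda^{1/2+\epsilon}$-neighborhood of $\lambda(L'_{X_\Delta})^{-1}S_j$, where $X_\Delta$ is the center of $\Delta$. Take $q=29/10$. Rescale, and apply \eqref{Bej} with $r=q/3$ and $\varrho\sim\lambda^{-1/2+\epsilon}$ on $O(\lambda^{4\epsilon})$ balls. This gives
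\[\int_\Delta|u_1u_2u_3|^{q/3}\le C_K\lambda^{-4+C\epsilon}\prod_j\big(\lambda^{7/4}\|u_{j,\Delta}\|_2\big)^{q/3}.\]
The sum over $\Delta$ is at most
\[C_K\lambda^{-4+\frac74q-\frac54(q-2)-1+C\epsilon}=C_K\lambda^{-\frac{21}{20}+C\epsilon}.\]
Since the $u_j$ are bounded, \eqref{tinf} follows.

Trilinear interpolation of \eqref{t2} and \eqref{tinf} proves the lemma with $\|f\|_p$ on the right. The frequencies $|\xi|\gg\lambda$ of $f$ contribute negligibly, so we may replace $\|f\|_p$ by $C_K\|f\|_{p,\lambda}$.
\end{proof}

\subsection{Decomposition}
Let $\chi_I\ge0$, supported in $2I$, be translates of one bump function forming a partition of unity at scale $\delta$. Products of such functions give partitions of unity $\{\chi_Q\}$ on $\R^4$ and $\{\chi_B\}$ on $\R^5$. They are indexed by $\delta$-cubes centered in $\delta\Z^4$ and $\delta\Z^5$. We keep only those $Q$ for which $\chi_Q$ does not vanish on $\I$. Let $X_Q$ be the center of $Q$, and $a_Q$ its first coordinate.

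Guided by \eqref{out}, we define multiplier operators $\Pi_I$ and $\Pi_{Q,J}$ on $\R^4$ with symbols
\[\chi_I\Big(\frac{\Xi_c}{\Xi_d}\Big)\beta_1\Big(\frac{\Xi_d}\lambda\Big),\qquad\chi_J\Big(-\frac{\Xi_b+3\tau a_Q^2\Xi_c}{\Xi_d}\Big)\beta_1\Big(\frac{\Xi_d}\lambda\Big).\]
Each symbol is a fixed $C_c^\infty(\R^2)$ function of two linear forms. So these operators are uniformly bounded on $L^\infty$. Interpolation with Plancherel's theorem gives, for any set $\mathcal S$ of intervals,
\begin{equation}\label{flat}
\sum_J\|\Pi_{Q,J}v\|_3^3\lesssim\|v\|_3^3,\qquad\Big\|\sum_{I\in\mathcal S}\Pi_Iv_I\Big\|_3^3\lesssim\#\mathcal S\sum_{I\in\mathcal S}\|v_I\|_3^3.
\end{equation}
Applied to $\chi_QT_\lambda f$, the operator $\Pi_I$ localizes the amplitude to $s\in3I$, and $\Pi_{Q,J}$ localizes it to $\psi\in3J$.

For a pair $\Lambda=(Q,J)$ put $a_\Lambda=a_Q$ and $T_\Lambda=\Pi_{Q,J}\chi_QT_\lambda$. Define the seminorm
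\[V(f)=\tau^\mu\lambda^{1/3}\Big(\sum_\Lambda\|T_\Lambda f\|_3^3\Big)^{1/3}.\]

\begin{lem}\label{bn}
Let $\|f\|_{p,\lambda}=1$. Then
\begin{equation}\label{bn1}
\tau^\mu\lambda^{1/3}\|T_\lambda f\|_{L^3(\I)}\lesssim V(f)+\delta^{\alpha_1}\N^*(\delta\lambda)+C_K\lambda^{-\epsilon_0}.
\end{equation}
If $\delta\le\phi\le1$ and $\tau\le\tau_0\phi$, then also
\begin{equation}\label{bn2}
V(f)\lesssim\phi^{\alpha_3}\N^*(\phi\lambda).
\end{equation}
\end{lem}

\begin{proof}
Every complex matrix $(z_{IJ})$ satisfies
\[\Big|\sum_{I,J}z_{IJ}\Big|\lesssim\max_I\Big|\sum_Jz_{IJ}\Big|+\max_J\Big|\sum_Iz_{IJ}\Big|+\max_{I,J}|z_{IJ}|+K^2\max\prod_{j=1}^3|z_{I_jJ_j}|^{1/3},\]
where the last maximum is over separated triples. To see this, take an entry of largest modulus and delete the rows and columns within $10\delta$ of it. Repeat this once. By inclusion--exclusion, the deleted entries have a sum bounded by the first three terms. The largest remaining entry, if there is one, forms a separated triple with the two chosen entries and is the smallest of the three.

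Apply this pointwise to $z_{IJ}=\Pi_{Q,J}\Pi_Iv_Q$, where $v_Q=\chi_QT_\lambda f$. Up to negligible errors, the full sum is $v_Q$, the row sums are $\Pi_Iv_Q$, and the column sums are $T_\Lambda f$. Take cubes, replace maxima by sums, integrate, and sum over $Q$. The last term is controlled by Lemma \ref{tri}, and the second gives $V(f)$.

By \eqref{flat}, the first and third terms contribute $\lesssim\sum_{Q,I}\|\Pi_Iv_Q\|_3^3$. In $\Pi_Iv_Q$ we may replace $f$ by $f_I$, the product of $f$ with a bump function of $y_1$ which equals $1$ on $4I$ and is supported in $5I$. So the sum is $\lesssim\sum_I\|T_\lambda f_I\|_{L^3(2\I)}^3$. Lemma \ref{resc} with $(\ell,\theta,\phi)=(\delta,1,1)$ and Lemma \ref{orth} now give \eqref{bn1}.

For \eqref{bn2}, partition $[-4,4]$ into intervals $J'$ of length $\sim\phi$. Let $f_{J'}$ be obtained from $f$ by a multiplier which localizes smoothly to $-\xi_2/\xi_3\in CJ'$ and $\xi_3\sim\lambda$. Since $-\zeta_1/\zeta_2=\psi+O(\tau)$, we may replace $f$ by $f_{J'}$ in $T_{(Q,J)}f$ whenever the center of $J$ is in $J'$. By \eqref{flat},
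\[\sum_\Lambda\|T_\Lambda f\|_3^3\lesssim\sum_{J'}\|T_\lambda f_{J'}\|_{L^3(2\I)}^3.\]
Apply Lemma \ref{resc} with $\ell=\theta=1$, and then Lemma \ref{orth}.
\end{proof}

\subsection{Incidences in phase space}
It remains to bound $V(f)$ when $\tau$ is not too small. We call the $\delta$-cubes $B\subset\R^5$ \emph{cells}. We keep the $O(K^5)$ cells in a fixed box which contains a neighborhood of all input covectors. Put
\[f_B=\Op\big(\chi_B(\mathbf y)\beta_1(\xi_3)\big)f,\qquad f_\cB=\sum_{B\in\cB}f_B.\]
In $V(f)$ we may replace $f$ by the sum of all the $f_B$. By Lemma \ref{orth},
\begin{equation}\label{cells}
\sum_B\|f_B\|_{p,\lambda}^p\lesssim\|f\|_{p,\lambda}^p.
\end{equation}

For $\Lambda=(Q,J)$ let $\widetilde\gamma_\Lambda$ be the curve \eqref{lift}, $|s|\le2$, with $X=X_Q$ and with $\psi$ the center of $J$. Write $B\sim\Lambda$ if $B$ is within $C\delta$ of $\widetilde\gamma_\Lambda$. For a suitable absolute $C$, the term $T_\Lambda f_B$ is negligible unless $B\sim\Lambda$. Note that, for a given $\Lambda$, only $O(1)$ cells $B\sim\Lambda$ have a given first coordinate.

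\begin{defn}
Let $\delta\le\theta\le1$, and partition $\R$ into intervals $\omega$ of length $\theta$. A \emph{$(k,M,\theta)$-splitting} of a set $\cB$ of cells is a family of subsets $\cB_\omega\subset\cB$ with two properties. Each cell lies in at most $M$ of the $\cB_\omega$. Whenever $a_\Lambda\in\omega$, at most $k$ cells $B\in\cB\setminus\cB_\omega$ satisfy $B\sim\Lambda$.
\end{defn}

\begin{lem}\label{split}
If $\cB$ has a $(k,M,\theta)$-splitting, then
\[V(f_\cB)\lesssim M^{\frac13}\theta^{\alpha_2}\N^*(\theta\lambda)\|f\|_{p,\lambda}+k^{\frac13}\delta^{\alpha_1}\N^*(\delta\lambda)\Big(\sum_{B\in\cB}\|f_B\|_{p,\lambda}^3\Big)^{\frac13}.\]
\end{lem}

\begin{proof}
For $a_\Lambda\in\omega$ write
\[T_\Lambda f_\cB=T_\Lambda f_{\cB_\omega}+\sum_{B\in\cB\setminus\cB_\omega,\ B\sim\Lambda}T_\Lambda f_B.\]
Each $T_\Lambda f_B$ is reproduced by the sum of the $O(1)$ operators $\Pi_I$ with $I$ near the first coordinate of $B$. Each $I$ arises in this way from $O(1)$ cells $B\sim\Lambda$. So the two inequalities in \eqref{flat} give
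\[\sum_\Lambda\|T_\Lambda f_\cB\|_3^3\lesssim\sum_\omega\|T_\lambda f_{\cB_\omega}\|_{L^3(2\I\cap\{a\in3\omega\})}^3+k\sum_{B\in\cB}\|T_\lambda f_B\|_{L^3(2\I)}^3.\]
Apply Lemma \ref{resc} with the parameters $(1,\theta,1)$ to the first sum, and with $(\delta,1,1)$ to the second. Finally, $\sum_\omega\|f_{\cB_\omega}\|_{p,\lambda}^3\lesssim M\|f\|_{p,\lambda}^3$ by Lemma \ref{orth}.
\end{proof}

We construct splittings by a deletion process. Start with all pairs $(\Lambda,B)$ such that $B\in\cB$ and $B\sim\Lambda$, and with all $\cB_\omega$ empty. Two moves are available.
\begin{enumerate}
\item[(i)] If some $\Lambda$ occurs in at least one and at most $k$ remaining pairs, delete these pairs.
\item[(ii)] For a chosen $B$ and $\omega$, delete the remaining pairs $(\Lambda,B)$ with $a_\Lambda\in\omega$, and put $B$ into $\cB_\omega$.
\end{enumerate}
Suppose that every pair is eventually deleted, and that (ii) is used at most $M$ times for each cell. Then the sets $\cB_\omega$ form a $(k,M,\theta)$-splitting, since (i) is used at most once for each $\Lambda$.

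For the first construction we need Guth's multilinear Kakeya inequality \cite{Gu}, in the form given in \cite{CV}. For $N$ tubes $T\subset\R^4$ of radius $O(\delta)$ and with unit directions $e(T)$,
\begin{equation}\label{MK}
\int\Big(\sum_{T_1,\dots,T_4}|e(T_1)\wedge\dots\wedge e(T_4)|\prod_j1_{T_j}\Big)^{1/3}\lesssim\delta^4N^{4/3}.
\end{equation}

\begin{lem}\label{inc1}
Let $\delta\le\theta\le1$. Every set of $n$ cells has a $(k,M,\theta)$-splitting with $k\lesssim\tau^{-1/2}\theta^{-3/2}n^{1/4}$ and $M\lesssim\log K$.
\end{lem}

\begin{proof}
Use (i) whenever possible. Use (ii) whenever it deletes at least one percent of the remaining pairs containing $B$, provided there are any. Then (ii) is used $O(\log K)$ times for each cell. Suppose the process stops with some pairs left, and let $N\ge1$ be the number of $\Lambda$ occurring in them. There are more than $kN$ such pairs.

Project $\R^5$ to $\R^4$ by dropping $y_3$. By \eqref{lift}, $\widetilde\gamma_\Lambda$ projects to a straight segment with direction $v(a)=(1,a,-\tau a^3,3\tau a^2)$, where $a=a_\Lambda$. These directions satisfy
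\[|v(a_1)\wedge\dots\wedge v(a_4)|=3\tau^2\prod_{i<j}|a_i-a_j|.\]

For a $\delta$-cube $B'\subset\R^4$, let $m(B')$ be the number of remaining pairs whose cell projects to $B'$. At most one percent of them have $a_\Lambda$ in any one $\omega$. So at least $m(B')^4/2$ ordered quadruples of these pairs have $\theta$-separated values of $a_\Lambda$. Each $\Lambda$ occurs in $O(1)$ of the pairs counted by $m(B')$. Applying \eqref{MK} to the $C\delta$-neighborhoods of the $N$ segments gives
\[\sum_{B'}m(B')^{4/3}\lesssim(\tau^2\theta^6)^{-1/3}N^{4/3}.\]
At most $n$ of the numbers $m(B')$ are nonzero. Hence, by H\"older's inequality,
\[kN\le\sum_{B'}m(B')\lesssim n^{1/4}(\tau^2\theta^6)^{-1/4}N.\]
This is impossible if $k$ is a large multiple of $\tau^{-1/2}\theta^{-3/2}n^{1/4}$.
\end{proof}

The second construction also uses the coordinate $y_3$.

\begin{lem}\label{inc2}
There is an absolute constant $C_0$ with the following property. If $C_0\delta\le\rho\le1$ and $\#\cB\le C_0^{-1}\tau^3\rho^{15}\delta^{-5}$, then $\cB$ has a $(\rho/\delta,\rho/\delta,\delta)$-splitting.
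\end{lem}

\begin{proof}
Use (i) with $k=\rho/\delta$ whenever possible. Whenever the remaining pairs containing a cell involve at most $\rho/\delta$ values of $a_\Lambda$, delete all of them by (ii). Suppose some pairs survive. Then each surviving $\Lambda$ is paired with cells having $\gtrsim\rho/\delta$ different first coordinates. Each surviving cell is paired with more than $\rho/\delta$ different values of $a_\Lambda$.

Fix a surviving pair $(\Lambda_1,B_0)$, and let $\mathbf y_0$ be the center of $B_0$. Consider paths
\[B_0,\ \Lambda_1,\ B_1,\ \Lambda_2,\ B_2,\ \Lambda_3,\ B_3\]
in which consecutive terms form surviving pairs. Let $a_j=a_{\Lambda_j}$, and let $t_j$ be the first coordinate of the center of $B_j$ minus that of $B_{j-1}$. Choosing the terms in succession, we obtain $\gtrsim(\rho/\delta)^5$ distinct points $(t_1,a_2,t_2,a_3,t_3)\in\delta\Z^5$. We may require that $|t_2|$, $|t_3|$, $|a_2-a_1|$ and $|a_3-a_2|$ are all $\gtrsim\rho$.

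Since $\widetilde\gamma_{\Lambda_j}$ is an integral curve of $Z_{a_j}$, the cell $B_3$ lies within $O(\delta)$ of
\[F(t_1,a_2,t_2,a_3,t_3)=e^{t_3Z_{a_3}}e^{t_2Z_{a_2}}e^{t_1Z_{a_1}}\mathbf y_0.\]
We claim that
\begin{equation}\label{jac}
|\det DF|=3\tau^3|a_2-a_1|^3|a_3-a_2|^4\,t_2^2\,|t_3|.
\end{equation}
By the model symmetries it suffices to check this for $\mathbf y_0=0$ and $a_1=0$. In that case
\begin{gather*}
F_1=t_1+t_2+t_3,\qquad F_2=a_2t_2+a_3t_3,\\
F_3=\tau\big(a_2^3t_2^2+(3a_2^2a_3-a_2^3)t_2t_3+a_3^3t_3^2\big),\\
F_4=-\tau(a_2^3t_2+a_3^3t_3),\qquad F_5=3\tau(a_2^2t_2+a_3^2t_3),
\end{gather*}
and \eqref{jac} follows by direct computation.

Let $E$ be the union of the $\delta$-cubes centered at our parameter points. Then $|E|\gtrsim\rho^5$, and $|\det DF|\gtrsim\tau^3\rho^{10}$ on $E$. By B\'ezout's theorem, the polynomial map $F$ has bounded multiplicity on the set where its Jacobian is nonzero. Therefore
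\[\tau^3\rho^{15}\lesssim|F(E)|\lesssim\delta^5\,\#\cB.\]
This is a contradiction if $C_0$ is large.
\end{proof}

\subsection{Closing the induction}
Normalize $\|f\|_{p,\lambda}=1$. Enumerate the cells $B_1,B_2,\dots$ in decreasing order of $\|f_B\|_{p,\lambda}$. By \eqref{cells},
\begin{equation}\label{order}
\|f_{B_i}\|_{p,\lambda}\lesssim i^{-1/p},\qquad\Big(\sum_{i\ge n}\|f_{B_i}\|_{p,\lambda}^3\Big)^{1/3}\lesssim n^{-\nu}.
\end{equation}

\begin{proof}[Proof of Proposition \ref{A}]
Take $\nu=\mu=1/12$. Then $p=12/5$ and $\alpha_1=\alpha_2=\alpha_3=0$. Let $0<\epsilon<1$ and $\theta=\delta^{\epsilon/2}$. If $\tau\le\tau_0\theta$, then $V(f)\lesssim\N^*(\theta\lambda)$ by \eqref{bn2}.

If $\tau>\tau_0\theta$, divide the cells into $O(\log K)$ blocks $\{B_i:n\le i<2n\}$ with $n$ dyadic. By Lemma \ref{inc1}, each block has a splitting with $k\lesssim\theta^{-2}n^{1/4}$ and $M\lesssim\log K$. In Lemma \ref{split} the factor $n^{1/12}$ coming from $k^{1/3}$ cancels the factor $n^{-1/12}$ coming from \eqref{order}. Summing over the blocks and using \eqref{bn1}, we obtain in both cases
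\[\N(\lambda)\le C(\log K)^2\big(\N^*(\theta\lambda)+\theta^{-1}\N^*(\delta\lambda)\big)+C_K\lambda^{-\epsilon_0},\qquad\lambda\ge\lambda_0(K).\]
Here $C$ does not depend on $K$. Choose $K$ so large that $16\theta<1$ and
\[C(\log K)^2\,16^\epsilon\,(\theta^\epsilon+\theta^{-1}\delta^\epsilon)\le1/2.\]
Induction on dyadic $\lambda$ then gives $\N(\lambda)\le C_K\lambda^\epsilon$. Since $\|f\|_{p,\lambda}\le\|f\|_p$, the proposition follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Bp}]
Take $\nu=1/1000$ and $\mu=1/800$, and let $p_1$ be the corresponding exponent $p$. Put $\rho=\delta^{1/40}$. If $\tau\le\tau_0\rho$, then $V(f)\lesssim\rho^{\mu-\nu}\N^*(\rho\lambda)$ by \eqref{bn2}.

Suppose $\tau>\tau_0\rho$. Let $\cB$ consist of the cells $B_i$ with $i\le\delta^{-9/2}$, and let $\cB'$ consist of the others. We have $\tau^3\rho^{15}\delta^{-5}\gtrsim\delta^{-9/2-1/20}$, so Lemma \ref{inc2} applies to $\cB$ when $K$ is large. Since $\alpha_1,\alpha_2\ge\frac13-4\mu$, Lemma \ref{split} gives
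\[V(f_\cB)\lesssim(\rho/\delta)^{1/3}\delta^{1/3-4\mu}\N^*(\delta\lambda)=\delta^{1/300}\N^*(\delta\lambda).\]
For $\cB'$ use the trivial splitting, with $M=0$ and $k\lesssim1/\delta$. By Lemma \ref{split} and \eqref{order},
\[V(f_{\cB'})\lesssim\delta^{-1/3}\delta^{\alpha_1}\delta^{9\nu/2}\N^*(\delta\lambda)=\delta^{1/4000}\N^*(\delta\lambda).\]

Since also $\alpha_1>0$ in \eqref{bn1}, every occurrence of $\N^*$ now carries a positive power of $\delta$. So for a fixed large $K$,
\[\N(\lambda)\le\tfrac12\max_{\delta\lambda/16\le\lambda'<\lambda}\N(\lambda')+C_K\lambda^{-\epsilon_0},\qquad\lambda\ge\lambda_0(K).\]
Choose $0<\epsilon_1\le\epsilon_0$ with $(16K)^{\epsilon_1}\le3/2$. Induction gives $\N(\lambda)\le C_K\lambda^{-\epsilon_1}$, which proves the proposition.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Be} I. Bejenaru, \emph{The almost optimal multilinear restriction estimate for hypersurfaces with curvature: the case of $n-1$ hypersurfaces in $\R^n$}, Int. Math. Res. Not. (2022); arXiv:2002.12488.

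\bibitem{BGHS} D. Beltran, S. Guo, J. Hickman, A. Seeger, \emph{The circular maximal operator on Heisenberg radial functions}, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) 23 (2022), 501--568.

\bibitem{BCT} J. Bennett, A. Carbery, T. Tao, \emph{On the multilinear restriction and Kakeya conjectures}, Acta Math. 196 (2006), 261--302.

\bibitem{B} J. Bourgain, \emph{Averages in the plane over convex curves and maximal operators}, J. Analyse Math. 47 (1986), 69--85.

\bibitem{BG} J. Bourgain, L. Guth, \emph{Bounds on oscillatory integral operators based on multilinear estimates}, Geom. Funct. Anal. 21 (2011), 1239--1295.

\bibitem{CV} A. Carbery, S. I. Valdimarsson, \emph{The endpoint multilinear Kakeya theorem via the Borsuk--Ulam theorem}, J. Funct. Anal. 264 (2013).

\bibitem{CL} C.-H. Cho, J. Lee, \emph{Improved restriction estimate for hyperbolic surfaces in $\R^3$}, J. Funct. Anal. 273 (2017).

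\bibitem{Ch} M. Christ, \emph{Convolution, curvature, and combinatorics: a case study}, Int. Math. Res. Not. (1998).

\bibitem{Go} W. M. Goldman, \emph{Complex Hyperbolic Geometry}, Oxford University Press, 1999.

\bibitem{Gu} L. Guth, \emph{The endpoint case of the Bennett--Carbery--Tao multilinear Kakeya conjecture}, Acta Math. 205 (2010).

\bibitem{Hu} A. Hulanicki, \emph{A functional calculus for Rockland operators on nilpotent Lie groups}, Studia Math. 78 (1984).

\bibitem{K1} J. Kim, \emph{Circular maximal functions on the Heisenberg group}, arXiv:1906.04627.

\bibitem{K2} J. Kim, \emph{Spherical averages on nilpotent groups}, arXiv:2610.36828.

\bibitem{LL} J. Lee, S. Lee, \emph{$L^p$--$L^q$ estimates for the circular maximal operator on Heisenberg radial functions}, arXiv:2107.01089.

\bibitem{L} S. Lee, \emph{Endpoint estimates for the circular maximal function}, Proc. Amer. Math. Soc. 131 (2003).

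\bibitem{LZ} S. Lee, S. Zhao, \emph{The strong type endpoint estimate for the local spherical maximal function}, arXiv:2610.27803.

\bibitem{MS} D. M\"uller, A. Seeger, \emph{Singular spherical maximal operators on a class of two step nilpotent Lie groups}, Israel J. Math. 141 (2004).

\bibitem{NaT} E. K. Narayanan, S. Thangavelu, \emph{An optimal theorem for the spherical maximal operator on the Heisenberg group}, Israel J. Math. 144 (2004).

\bibitem{NeT} A. Nevo, S. Thangavelu, \emph{Pointwise ergodic theorems for radial averages on the Heisenberg group}, Adv. Math. 127 (1997).

\bibitem{RSS} J. Roos, A. Seeger, R. Srivastava, \emph{Lebesgue space estimates for spherical maximal functions on Heisenberg groups}, Int. Math. Res. Not. (2022).

\bibitem{Sc} W. Schlag, \emph{A generalization of Bourgain's circular maximal theorem}, J. Amer. Math. Soc. 10 (1997).

\bibitem{SS} W. Schlag, C. D. Sogge, \emph{Local smoothing estimates related to the circular maximal theorem}, Math. Res. Lett. 4 (1997).

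\bibitem{St} E. M. Stein, \emph{Maximal functions. I. Spherical means}, Proc. Nat. Acad. Sci. U.S.A. 73 (1976).

\bibitem{TW} T. Tao, J. Wright, \emph{$L^p$ improving bounds for averages along curves}, J. Amer. Math. Soc. 16 (2003).

\bibitem{Z} J. Zahl, \emph{On maximal functions associated to families of curves in the plane}, arXiv:2307.05894.

\bibitem{Zw} M. Zworski, \emph{Semiclassical Analysis}, American Mathematical Society, 2012.

\end{thebibliography}

\end{document}
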